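\documentclass[a4paper,reqno]{article}
\usepackage[english]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,tikz-cd,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sH}{\mathsf H}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\C}{\mathbb C}
\newcommand{\Gs}{G^{\mathrm{sing}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
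\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\title{BV-BFV quantization of gravity and Segal's axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Euclidean quantum gravity, expanded around Einstein metrics in any dimension $N\ge4$, satisfies Segal's axioms in their BV-BFV form to all orders of renormalized perturbation theory. We construct the spaces of states and a nilpotent BFV operator, and we prove the modified quantum master equation and the gluing formula.
\end{abstract}

\tableofcontents

\section{Introduction}

Segal's axioms \cite{Seg88,KS21} express the locality of a quantum field theory as a gluing law. A closed hypersurface carries a space of states, a manifold with boundary defines a state, and the state of a glued manifold is obtained by pairing those of its parts. The BV-BFV formalism \cite{CMR14,CMR18} adapts these axioms to perturbative gauge theories. There the space of states carries a differential $\Omega$, the state depends on finitely many residual fields, and gauge invariance is expressed by the modified quantum master equation (mQME) $(\Omega+\Delta)Z=0$.

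For gravity in dimension $N\ge4$, the literature has concentrated on the classical half of this programme. The Einstein--Hilbert theory has a BV-BFV structure \cite{CS16}, while the standard Palatini--Cartan (PC) theory does not \cite{CS19}. Building on \cite{CCS21}, Canepa and Cattaneo \cite{CC25} repair this on cylinders by a BV pushforward, as a semiclassical step towards a quantization obeying Segal's axioms (see \cite{CC24,CFT26} for corners). In this paper we construct such a quantization.

The first obstacle is renormalization. The quantum BV-BFV formalism has been carried out for topological theories \cite{CMR18} and for two-dimensional Yang--Mills theory \cite{IM19}. Kandel, Mnev and Wernli \cite{KMW21} prove gluing for the two-dimensional scalar field, and they leave open the compatibility of renormalization with gluing in higher dimensions. Regularizations adapted to gluing are studied in \cite{MW24,Iva24}, and the three-dimensional quartic model is treated in \cite{Iva26}. We are not aware of a gluing theorem for an interacting gauge theory with propagating degrees of freedom. Gravity brings further difficulties: its counterterms contain arbitrarily many derivatives, its kinetic operators have zero and negative modes, and its constraints must be realized by an operator that squares to zero.

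Let us state the result. An \emph{Einstein germ} $\Sigma$ is a closed $(N-1)$-manifold with the germ at $t=0$ of a Riemannian Einstein metric $dt^2+g_t$ on $\Sigma\times\mathbb R$. Reversing $t$ gives $\overline\Sigma$. An \emph{Einstein bordism} $M$ is a compact Riemannian Einstein manifold with the germ of an extension across its boundary; we regard $\partial M$ as an Einstein germ with $M$ on the side $t\le0$. We make no assumption on the topology, the cosmological constant, the extrinsic curvature or the spectrum. The metric is expanded as $g+\lambda h$, with $\lambda^2$ proportional to $\hbar G_{\mathrm{Newton}}$. We omit the classical factor $e^{-S_{\mathrm{EH}}(g)/\lambda^2}$, which is multiplicative under gluing.

\begin{theorem}\label{t:main}
Let $N\ge4$. There is a choice of local covariant counterterms for gravity such that the following holds over $R=\C[\lambda]/(\lambda^{n+1})$, for every $n$.
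\begin{enumerate}[label=(\roman*)]
\item \emph{States.} Every Einstein germ $\Sigma$ has a complete bornological $R$-module $\cH_\Sigma$, with
\[
\cH_{\Sigma\sqcup\Sigma'}=\cH_\Sigma\hot_R\cH_{\Sigma'},\qquad \cH_\emptyset=R.
\]
It is free over $R$, and $\cH_\Sigma/\lambda\cH_\Sigma$ is the inductive limit of the Fock spaces of the linearized gauge-fixed theory on slices approaching $\Sigma$.
\item \emph{BFV operator.} There are a bounded operator $\Omega$ on $\cH_\Sigma$ of ghost number one with $\Omega^2=0$, and a bounded, nondegenerate, $\Omega$-invariant pairing $\cH_\Sigma\times\cH_{\overline\Sigma}\to R$.
\item \emph{mQME.} Every Einstein bordism $M$ admits a finite-dimensional space $T^*[-1]\cY$ of residual fields. For each admissible choice there is a $\cH_{\partial M}$-valued function $Z_M$ of the residual fields with
\[
(\Omega+\Delta)Z_M=0.
\]
The states for any two choices are BV pushforwards of the state for a third one.
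\item \emph{Gluing.} We have $Z_{M\sqcup M'}=Z_M\otimes Z_{M'}$. If $M^\#$ is obtained from $M$ by gluing two boundary components $\Sigma$ and $\overline\Sigma$, and $\tr_\Sigma$ denotes the pairing of the corresponding factors, then
\[
Z_{M^\#}=\tr_\Sigma Z_M .
\]
The same holds with arbitrary local insertions in the interior of $M$.
\item \emph{Normalization.} For closed $M$, $Z_M$ is the renormalized Feynman expansion of the path integral, including its zeta-regularized determinants.
\end{enumerate}
All these data are natural under isometries and compatible with lowering $n$.
\end{theorem}

Part (i) is what gives the gluing formula its content. Without it, one could take for $\cH_\Sigma$ the span of all bordisms bounding $\Sigma$.

The proof rests on the following observation. At a given order in $\lambda$ there are finitely many vertices. Hence, among sufficiently many parallel slices near $\Sigma$, one stays away from all of them, and we can cut there as in a Gaussian theory. This is the idea behind the Weiss covers of \cite{CG17}; here it becomes the telescoping identity \eqref{e:gap}. No vertex ever touches a cut, so no boundary counterterms are needed. The operator $\Omega$ is the BRST current smeared over a thin layer, and its properties follow from Ward identities in the interior. The following diagram shows how the steps fit together.

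\begin{center}
\begin{tikzcd}[row sep=3.5em, column sep=6em]
S_{\mathrm{PC}} \arrow[r,"\text{BV pushforward}","\text{Section \ref{s:classical}}"'] & S \arrow[r,"\text{renormalization}","\text{Theorem \ref{t:QME}}"'] & S_0+V \arrow[d,"\text{Theorem \ref{t:Omega}}"] \\
\cA_X \arrow[r,"\text{telescoping}","\text{Theorem \ref{t:gluing}}"'] & (\cH_\Sigma,Z_M) \arrow[r,"\text{mQME}","\text{Theorem \ref{t:mQME}}"'] & (\cH_\Sigma,\Omega,Z_M)
\end{tikzcd}
\end{center}
Here $\cA_X$ denotes the Gaussian amplitudes of Definition~\ref{d:amplitude}.

Several ingredients come from elsewhere. Germs and inductive limits of state spaces are as in \cite{KS21}. The renormalization scheme is a variant of Speer's \cite{Spe68}; see \cite{DZ21} for manifolds. The anomalous Ward identity, and its use for BRST currents, come from the Lorentzian algebraic approach \cite{BD08,Hol08,FR13}, in which smoothened boundaries have recently been considered \cite{RS26}. The absence of anomalies in four-dimensional gravity is argued in \cite{BFR16} from \cite{BBH95}. We need counterterms that are natural in the background, in every dimension, and we prove the corresponding statement.

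Theorem~\ref{t:main} concerns formal power series in Riemannian signature. Gravity is treated as an effective theory, so the counterterms are not unique. We work in de Donder gauge and only discuss changes of gauge in the interior. We do not compute the cohomology of $\Omega$, and we do not address unitarity or corners.

\subsection*{Summary of the paper}
Section~\ref{s:ren} sets up renormalized products and their Ward identity. In Section~\ref{s:gravity}, we describe the BV theory of gravity and solve the quantum master equation, postponing a cohomological computation to Appendix~\ref{a:anomaly}. Section~\ref{s:free} treats Gaussian amplitudes. In Section~\ref{s:states}, we construct the interacting states and prove the gluing formula. The BFV operator and the mQME are the subject of Section~\ref{s:BFV}.

\section{Generalities on renormalized products}\label{s:ren}

In this section $X$ is a Riemannian $N$-manifold without boundary, not necessarily compact or orientable. \emph{Natural} means compatible with all local isometries, including those that reverse the orientation. The Koszul sign rule is understood throughout.

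\subsection{Fields and propagators}
Fix two tensor bundles $E_0,E_1$ with natural operators $P_i=\nabla^*\nabla+Y_i$, where $Y_i$ is a symmetric endomorphism linear in the curvature. A field is a triple $\Phi=(h,c,\bar c)$, where $h$ is a section of $E_0$ and $c,\bar c$ are odd sections of $E_1$ of ghost numbers $1,-1$. We set
\[
\langle\Phi,\Phi\rangle=|h|^2+2\langle\bar c,c\rangle,\qquad S_0=\tfrac12\int_X\langle\Phi,P\Phi\rangle .
\]
Like $P$, every operator or quadratic form $\Theta$ on fields will be a pair $(\Theta_0,\Theta_1)$ of real ones, the second acting on both ghosts. We call it positive if both members are, and we set $\Ber\Theta=\det\Theta_0/(\det\Theta_1)^2$.

The antifields $\Phi^\dag=(h^\dag,c^\dag,\bar c^\dag)$ are sections of the same bundles, of ghost numbers $-1,-2,0$. They are never integrated over. The BV bracket is denoted by $(\ ,\ )$. A \emph{local functional} is the integral of a density that is polynomial in the jets of $\Phi,\Phi^\dag$ with smooth complex coefficients, compactly supported unless stated otherwise. A \emph{multilocal functional} is a sum of products of local ones.

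A \emph{parametrix} is a symmetric kernel $G$ such that $K_G\coloneqq1-PG$ is smooth. Let $r$ be the geodesic distance. Hadamard's construction gives a natural formal series in integer powers of $r$ and in $\log r$ that describes the singularity of every parametrix. Let $\Gs$ be a symmetrized Borel sum of it, supported near the diagonal. It is unique up to a smooth kernel that is flat along the diagonal, and $G-\Gs$ is smooth. Set
\[
G_z=r^z\,\Gs+(G-\Gs),\qquad \partial_G=\tfrac12\Big\langle G,\frac{\delta^2}{\delta\Phi^2}\Big\rangle .
\]

Let $A$ be a product of $m$ local functionals. For large $\operatorname{Re}z_e$, the expression $\partial_{G_{z_1}}\cdots\partial_{G_{z_j}}A$ is a sum over graphs of convergent integrals over $X^m$. Split each edge into its two summands and lift the integrand to the compactified configuration space \cite{AS94}. There $r(x_a,x_b)$ is a positive smooth function times a monomial in the boundary defining functions. The integrand is therefore polyhomogeneous, with exponents of the form $\sum_{e\in\mathsf E}z_e+\text{integer}$, where $\mathsf E$ is a set of collapsing edges. By Taylor expansion the integral continues meromorphically, and its poles through $z=0$ lie on the hyperplanes $\sum_{e\in\mathsf E}z_e=0$.

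For such a germ, let $\ev$ be the constant term of its iterated Laurent expansion, averaged over all orderings of the variables. This map is linear, and it is multiplicative on germs in disjoint sets of variables. A variable that does not occur in any pole may be set to zero before applying it.

\begin{definition}
The \emph{renormalized product} of a multilocal functional $A$ is
\[
T_G(A)=\sum_{j\ge0}\frac1{j!}\ev\big(\partial_{G_{z_1}}\cdots\partial_{G_{z_j}}A\big).
\]
\end{definition}

\begin{lemma}\label{l:T}
The functional $T_G(A)$ is a polynomial whose kernels are distributions supported in $\supp A$. It has the following properties.
\begin{enumerate}
\item It is independent of the choice of $\Gs$ and commutes with isometric open embeddings.
\item If $\Xi$ is a smooth symmetric kernel, then $T_{G+\Xi}=e^{\partial_\Xi}T_G$.
\item If $A,A'$ have disjoint supports, then $T_G(AA')=T_G(A)\star T_G(A')$, where $\star$ is the sum over all contractions with $G$ between the two factors.
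\item The value of a graph is the product of the values of its components, and trees have their unregularized values.
\item If one factor of $A$ is $\int fL$, with $L$ a local density and $f\in C_c^\infty(X)$, then $T_G(A)=\int f\tau$. Here $\tau(x)$ is independent of $f$, and its kernels depend smoothly on $x$. They also depend smoothly on any parameter on which the metric and $G$ depend smoothly.
\end{enumerate}
\end{lemma}

\begin{proof}
Changing $\Gs$ by a flat kernel $\Xi$ changes $G_z$ by $(r^z-1)\Xi$. This is smooth, entire in $z$ and zero at $z=0$, so graphs containing it are killed by $\ev$. This proves (1). Part (2) follows from $(G+\Xi)_z=G_z+\Xi$. In (3), the edges joining $A$ to $A'$ cannot collapse. We set their variables to zero and use the multiplicativity of $\ev$, which also gives the first half of (4). Near $z=0$, $G_z$ is a holomorphic family of pseudodifferential operators. A tree is a composition of these with pointwise products, so it has no pole. For (5), the projection of the compactified configuration space to the first point is a submersion on every face. The continuation can thus be performed along its fibres, with $x$ and the parameters held fixed.
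\end{proof}

\subsection{The Ward identity}
Consider the operator
\[
D_G=\Big\langle P\Phi-K_G\frac{\delta}{\delta\Phi},\frac{\delta}{\delta\Phi^\dag}\Big\rangle .
\]
It is $(S_0,\ )$ minus the BV Laplacian regularized by $K_G$, as in \cite{Cos11}. Since $K_GP=P-PGP$ is symmetric and $e^{\partial_\Xi}\Phi e^{-\partial_\Xi}=\Phi+\Xi\frac\delta{\delta\Phi}$, we have
\begin{equation}\label{e:D}
D_G^2=0,\qquad e^{\partial_\Xi}D_G=D_{G+\Xi}\,e^{\partial_\Xi}.
\end{equation}
Moreover, $D_G$ is a derivation of $\star$ on functionals with disjoint supports. Indeed, the cross terms combine into the kernel $K_G+PG$, which vanishes off the diagonal.

A \emph{polynomial density} is a linear combination of complete metric contractions of covariant derivatives of the curvature, the fields and the antifields, times the Riemannian density. Its \emph{weight} is the number of derivatives, with the curvature counting as two, plus the number of antifields.

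\begin{proposition}\label{p:Ward}
There are unique graded symmetric multilinear maps $\cQ_m$ of ghost number one on local functionals such that $\cQ(W)=\sum_{m\ge1}\frac1{m!}\cQ_m(W,\dots,W)$ satisfies
\begin{equation}\label{e:Ward}
D_GT_G(e^W)=T_G\big(\cQ(W)\,e^W\big)
\end{equation}
as a formal series in the even argument $W$. They have the following properties.
\begin{enumerate}
\item They are natural, independent of $G$, and lower the number of antifields by one. The support of $\cQ_m(W_1,\dots,W_m)$ lies in $\bigcap_i\supp W_i$.
\item The derivative $\cQ'_W$ of $\cQ$ at $W$ satisfies $\cQ'_W(\cQ(W))=0$.
\item If $W_i$ has degree $k_i$ in $(\Phi,\Phi^\dag)$, then $\cQ_m(W_1,\dots,W_m)$ is a sum over $\ell\ge0$ of terms $\cQ^\ell_m$ of degree $2+\sum_i(k_i-2)-2\ell$. The tree part is $\cQ^0(W)=(S_0,W)-\frac12(W,W)$.
\item On polynomial densities of weights $w_i$, the map $\cQ_m^\ell$ gives a polynomial density of weight $3+\sum_i(w_i-2)+\ell(N-2)$.
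\end{enumerate}
\end{proposition}

By (1), $\cQ$ extends to local functionals of arbitrary support, taken modulo constants. This is how (4) is meant.

\begin{proof}
Using auxiliary odd parameters, we may take all $W_i$ even. Equation \eqref{e:Ward} requires that $T_G(\cQ_m(W_1,\dots,W_m))$ be equal to
\[
\mathcal R_m=D_GT_G(W_1\cdots W_m)-\sum_{\emptyset\ne I\subsetneq\{1,\dots,m\}}T_G\Big(\cQ_{|I|}(W_I)\prod_{i\notin I}W_i\Big).
\]
We construct $\cQ_m$ by induction on $m$, with the support property and with the property that $\cQ_m(\int fL,W_2,\dots,W_m)=\int fL'$ for a local density $L'$ independent of $f$.

Suppose that the $W_i$ split into two nonempty groups with disjoint supports. The terms in which $I$ meets both groups vanish. By Lemma~\ref{l:T}(3), the derivation property and the induction hypothesis, the other terms cancel. Hence $\mathcal R_m=0$ in this case.

In general, let $W_1=\int fL$. By Lemma~\ref{l:T}(5), $\mathcal R_m=\int f\tau$ with $\tau$ smooth in $x$. Decompose all $W_i$ by a partition of unity with supports of diameter $\varepsilon$. Only the terms whose supports form a connected cluster survive. Letting $\varepsilon\to0$, we find that the kernels of $\tau(x)$ are supported at $(x,\dots,x)$, and that $\tau(x)=0$ unless $x\in\supp W_i$ for all $i\ge2$. Hence $\tau$ is a local density with smooth coefficients. On local densities $T_G$ acts by self-contractions with $G-\Gs$, so it is unipotent, and we put $L'=T_G^{-1}\tau$. This proves existence and uniqueness. The rest of (1) follows from the recursion, Lemma~\ref{l:T}(1,2) and \eqref{e:D}.

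Applying $D_G$ to \eqref{e:Ward} and using $\cQ(W)^2=0$ gives $T_G(\cQ'_W(\cQ(W))e^W)=0$. The map $B\mapsto T_G(Be^W)$ is injective on local functionals, so (2) follows.

For (3), write $T_G(e^W)=e^I$, where $I$ is the sum of the connected graphs. Then \eqref{e:Ward} says that $e^{-I}D_Ge^I$ is the sum of the connected graphs with one marked vertex $\cQ(W)$. The former has only terms of loop order $\ell\ge0$, so by induction on $m$ the same holds for $\cQ(W)$. Let $\widehat\Phi$ solve $\widehat\Phi=\Phi+G\frac{\delta W}{\delta\Phi}(\widehat\Phi)$. The trees with a marked vertex $B$ sum to $B(\widehat\Phi)$. In particular, the first derivatives of the tree part $I_0$ at $\Phi$ are those of $W$ at $\widehat\Phi$. It follows that
\[
P\Phi-K_G\frac{\delta I_0}{\delta\Phi}=P\widehat\Phi-\frac{\delta W}{\delta\Phi}(\widehat\Phi).
\]
So the tree part of $e^{-I}D_Ge^I$ is $\big((S_0,W)-\frac12(W,W)\big)(\widehat\Phi)$, as claimed.

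For (4), expand $L'$ in the symmetrized covariant derivatives of $\Phi,\Phi^\dag$, and let $\alpha$ be one of the coefficients. It is a natural tensor, it depends only on the germ of the metric, and it is smooth in families. By the Peetre--Slov\'ak theorem \cite{Slo88}, near the flat jet it is a smooth function of a finite jet $j$ of the metric in normal coordinates (cf.\ \cite{KM16}).

The rescaling $g\mapsto\mu^{-2}g$ multiplies the Taylor coefficients of order $k$ by $\mu^k$; we write this as $j\mapsto\mu\cdot j$. Apart from overall powers of $\mu$, it replaces $r^z$ by $\mu^{-z}r^z$ and $\log r$ by $\log r-\log\mu$. Therefore $\alpha(\mu\cdot j)=\mu^wp_j(\log\mu)$ with $p_j$ a polynomial. By dimensional analysis, $w$ is the weight stated in (4) minus the weight of the field monomial that $\alpha$ multiplies. The left-hand side is smooth at $\mu=0$, so $p_j$ is constant, and it is zero if $w<0$. Thus $\alpha(j)$ is the Taylor coefficient of $\mu^w$, which is a polynomial of weight $w$ in $j$. By the invariant theory of $O(N)$, $L'$ is a polynomial density.
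\end{proof}

\section{The BV theory of gravity on Einstein backgrounds}\label{s:gravity}

\subsection{The classical theory}\label{s:classical}
In the PC action, write the connection as the Levi-Civita connection of the coframe plus a tensor $v$. Up to a total derivative, one gets the Einstein--Hilbert action plus a nondegenerate algebraic quadratic form in $v$. The rotational part of the coframe forms a trivial pair with the internal ghost. These are generalized auxiliary fields \cite{BBH95}. As in \cite{CC25}, the BV pushforward along them is a finite-dimensional integral at each point. We discard its ultralocal determinant and take the resulting metric theory as the definition of the theory to be quantized.

Let $g$ be an Einstein metric, $\Lambda=\frac{N-2}{2N}\mathrm{Scal}(g)$ and $\widehat g=g+h$. We take $E_0=S^2T^*X$ and $E_1=TX$. The BV action, with a nonminimal term added, is
\begin{equation}\label{e:BV}
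-2\int\big(\mathrm{Scal}(\widehat g)-2\Lambda\big)\mathrm{vol}_{\widehat g}+\int\Big(\langle h^\dag,L_c\widehat g\rangle+\tfrac12\langle c^\dag,[c,c]\rangle+|\bar c^\dag|^2\Big)\mathrm{vol}_g .
\end{equation}
It satisfies the classical master equation. We drop its constant term, and also its linear term, which is a total derivative.

We apply two linear canonical transformations. The first is $\Phi^\dag\mapsto\Phi^\dag+\delta\Psi/\delta\Phi$, with the de Donder fermion $\Psi=\int\langle\bar c,\operatorname{div}h-\frac12d\tr h\rangle$. Up to the sign of $\bar c$, the quadratic part at $\Phi^\dag=0$ becomes
\[
\int\tfrac12\big\langle h-\tfrac12(\tr h)g,P_0h\big\rangle+\langle\bar c,P_1c\rangle,\qquad P_0=\nabla^*\nabla-2\mathring R,\quad P_1=\nabla^*\nabla-\mathrm{Ric},
\]
where $\mathring R$ is the action of the curvature on symmetric tensors. The second multiplies the trace part of $h$ by $i\sqrt{2/(N-2)}$, as in \cite{GHP78}. Since $P_0$ preserves the trace decomposition, the quadratic part is now the functional $S_0$ of Section~\ref{s:ren}.

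We call the resulting action $S=S_0+\int L_0$. The density $L_0$ is a formal series of polynomial densities of weight $2$. Each of its terms is at least cubic, or is quadratic and contains an antifield. The same expression defines $L_0$ for all metrics, and $(S,S)=0$ holds for the Einstein ones.

\subsection{The quantum master equation}

\begin{proposition}\label{p:anomaly}
Let $N\ge4$, and let $O$ be a formal series of polynomial densities of ghost number $1$ and weight $w$. Suppose that $(S,\int O)=0$ on all Einstein manifolds. Then there is a formal series $L$ of polynomial densities, of ghost number $0$ and weight $w-1$ and without field-independent term, such that $\int O=(S,\int L)$ on all Einstein manifolds.
\end{proposition}

The proof is given in Appendix~\ref{a:anomaly}.

\begin{theorem}\label{t:QME}
Let $N\ge4$. There are formal series $L_\ell$, $\ell\ge1$, of polynomial densities of ghost number $0$ and weight $2+\ell(N-2)$, without field-independent terms, such that
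\[
V=\sum_{\ell\ge0}\lambda^{2\ell-2}\int L_\ell(\lambda\Phi,\lambda\Phi^\dag)
\]
satisfies the quantum master equation $\cQ(-V)=0$ on every Einstein manifold.
\end{theorem}

\begin{proof}
For any such $V$, Proposition~\ref{p:Ward}(3,4) gives
\[
\cQ(-V)=\sum_{\ell\ge0}\lambda^{2\ell-2}\int O_\ell(\lambda\Phi,\lambda\Phi^\dag),
\]
with $O_\ell$ a series of polynomial densities of weight $3+\ell(N-2)$. Each coefficient is a finite sum, because every term of $V$ contains a factor $\lambda$ or an antifield. On Einstein manifolds $\int O_0=-\frac12(S,S)=0$.

Suppose that $L_1,\dots,L_{\ell-1}$ have been chosen so that $\int O_j=0$ for $j<\ell$, and provisionally set $L_\ell=0$. The lowest order of Proposition~\ref{p:Ward}(2) reads $(S,\int O_\ell)=0$. Let $L_\ell$ be the primitive given by Proposition~\ref{p:anomaly}. Adding it changes $\int O_\ell$ by $-(S,\int L_\ell)$ and does not affect the lower orders.
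\end{proof}

We fix such a $V$ once and for all. For a function $\rho$, we denote by $V(\rho)$ the functional obtained by multiplying its density by $\rho$. Note that $V(\rho)=O(\lambda)$ when the antifields vanish near $\supp\rho$.

\section{Gaussian amplitudes}\label{s:free}

\subsection{Slices and Fock spaces}
The operator $P$ need not be positive, but its energy near a hypersurface can be made so by a boundary term. For a connected germ $\Sigma$ set $\kappa=2+\max_\Sigma|Y|$. For a compact region $X$ bounded by level sets of $t$ in one or several germs, with outer normal $\mathbf n$, set
\[
\cE_X(u)=\int_X\big(|\nabla u|^2+\langle u,Yu\rangle\big)+\int_{\partial X}\kappa\,t\,\langle\partial_t,\mathbf n\rangle|u|^2 .
\]
This is additive under gluing. On a slab $[t',t'']\coloneqq\Sigma\times[t',t'']$, the boundary term is the integral of $\operatorname{div}(\kappa t|u|^2\partial_t)$. The total density at $t=0$ is then at least $|\nabla u|^2+2|u|^2$. Hence $\cE$ is coercive on $H^1$ of every slab close enough to $\Sigma$. All indices $k,l,m$ below are taken large enough to stay in this region.

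The $k$-th \emph{slice} of $\Sigma$ is the level set $t=t_k\coloneqq-2^{-k}$, so the slices of $\overline\Sigma$ lie at $t=-t_l$. The collars $C_k=\{|t-t_k|\le2^{-k-3}\}$ are pairwise disjoint, and the slice divides $C_k$ into two halves $C_k^\pm$. Let $\langle\varphi,\Theta_k^\pm\varphi\rangle$ be the minimum of $\cE_{C_k^\pm}$ over the sections equal to $\varphi$ on the slice. The $\Theta_k^\pm$ are Dirichlet-to-Neumann operators; they are positive and elliptic of order one.

Let $\mathbb E_k$ be the Gaussian expectation on the fields of the slice with covariance $\Theta_k^{-1}$, where $\Theta_k=\Theta_k^-+\Theta_k^+$. The \emph{Fock space} $\sH_k$ is the Hilbert tensor product of two factors. The first is $L^2$ of the Gaussian measure for the even variables. The second is the fermionic Fock space of Wick polynomials in the odd variables. Polynomials are dense in $\sH_k$, and multiplication by an odd linear form $\langle f,\varphi\rangle$ has norm $O(\|f\|_{L^2})$. We use the perfect bilinear pairing
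\begin{equation}\label{e:freepairing}
(x,y)\mapsto\left(\frac{\Ber P_{C_k}}{\Ber P_{C_k^-}\Ber P_{C_k^+}}\right)^{-1/2}\mathbb E_k[xy].
\end{equation}
The determinants are zeta-regularized. They are taken with the Robin conditions defined by $\cE$ on $\partial C_k$ and, for the halves, with Dirichlet conditions on the slice.

\subsection{Pieces and residual fields}
A \emph{residual map} is a linear map $F$ from the fields to a finite-dimensional graded Euclidean space $\cY$, given by integration against smooth sections supported in the interior. As always, it is a pair $(F_0,F_1)$. We denote by $(a,a^\dag)$ the coordinates on $T^*[-1]\cY$ and by $\Delta=\langle\partial_a,\partial_{a^\dag}\rangle$ its BV Laplacian. Functions of the residual fields are smooth in $a$ and formal power series in $a^\dag$.

\begin{definition}\label{d:amplitude}
A \emph{piece} is a compact manifold $X$ bounded by slices, which contains the adjacent half-collars disjointly, together with a residual map $F$. We require that $F$ be supported in the complement $X^\circ$ of the half-collars, and that $\cE_{X^\circ}(u)+|Fu|^2$ be coercive on $H^1(X^\circ)$.

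Let $P_X=P+F^*F$ with Dirichlet conditions, which is then positive, and let $G=P_X^{-1}$. For boundary values $\varphi$, let $u$ solve $(P+F^*F)u=F^*a$ with $u|_{\partial X}=\varphi$. Set
\[
\sigma(\varphi,a)=\cE_X(u)+|Fu-a|^2-\sum\langle\varphi,\Theta_k^\pm\varphi\rangle,
\]
where the sum runs over the half-collars of $X$. The \emph{amplitude} of a multilocal functional $A$ supported in the interior of $X$ is
\[
\cA_X[A](\varphi,a,a^\dag)=(\Ber P_X)^{-1/2}\,e^{-\sigma(\varphi,a)/2}\;T_G(A)(u,F^*a^\dag).
\]
\end{definition}

Here $G$ is a parametrix for $P$ on the interior, since $K_G=F^*FG$ is smooth. The amplitude is the renormalized integral of $A$ against $\exp(-\frac12\cE_X(\Phi)-\frac12|F\Phi-a|^2)$, divided by the reference Gaussians of the half-collars. It is multiplicative under disjoint unions. A slab between two slices is a piece with $F=0$.

\begin{lemma}\label{l:nuclear}
The amplitude $\cA_X[A]$ is a function of the residual fields with values in the projective tensor product of the Fock spaces of the components of $\partial X$.
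\end{lemma}

\begin{proof}
Near a slice, the difference between $u$ and the minimizer on the half-collar solves the homogeneous equation with zero boundary value. It is thus smooth up to the slice, even for distributional $\varphi$. Hence $\sigma$ has a smooth kernel. The polynomial $T_G(A)(u,F^*a^\dag)$ has smooth kernels as well, because the Poisson kernel is smooth on $\supp A\times\partial X$.

On each half-collar $\cE(u)\ge\langle\varphi,\Theta^\pm_k\varphi\rangle$. Together with the coercivity on $X^\circ$, this gives $\sigma+C|a|^2\ge0$ for some constant $C$. Up to the factor $e^{C|a|^2/2}$, the even part of $e^{-\sigma/2}$ is therefore the Fourier transform of a Gaussian measure on $L^2(\partial X,E_0)\oplus\cY_0$. In other words, it is a Bochner integral of products $\prod_be^{i\langle j_b,\varphi_b\rangle}$ over the components of $\partial X$, times a phase in $a$.

Now expand the other smooth kernels in eigenfunctions. The polynomial factor becomes an absolutely convergent sum of products of linear forms, each involving a single component. Multiplying them by the phases does not change their norms. The odd part of $e^{-\sigma/2}$ becomes a product $\prod_j(1+\gamma_jf_jf'_j)$, with $\sum_j|\gamma_j|<\infty$ and with uniformly bounded odd linear forms $f_j,f'_j$ of the same kind. This product acts boundedly on the projective tensor product. The same bounds hold for the derivatives in $a$.
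\end{proof}

\subsection{Gluing and BV pushforward}

\begin{proposition}\label{p:free}
Let $(X,F)$ be a piece.
\begin{enumerate}
\item Suppose that two components of $\partial X$ are the two sides of one slice, and let $X^\#$ be the glued piece. Then $\cA_{X^\#}[A]$ is the contraction of $\cA_X[A]$ with \eqref{e:freepairing}. This also holds with the remaining boundary values held fixed.
\item Let $F'$ be another residual map supported in $X^\circ$, and normalize $\int e^{-|a'|^2/2}da'=1$. Then the amplitude for $F$ is the BV pushforward of the amplitude for $F\oplus F'$ along the Lagrangian $\{a'^\dag=0\}$.
\item If $D_GT_G(A)=T_G(A')$, then $\cA_X[A']=-\Delta\cA_X[A]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\varphi$ be the common value on the two copies of the slice. Let $\Pi\varphi$ be the corresponding solution $u$ when $a$ and the other boundary values vanish. The part of $\sigma+\langle\varphi,\Theta_k\varphi\rangle$ quadratic in $\varphi$ is given by a positive operator $\Theta$, and $\Theta-\Theta_k$ is smoothing. For a polynomial $p$ with smooth kernels, Gaussian integration gives
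\[
\mathbb E_k[e^{-\sigma/2}p]=\Ber(\Theta\Theta_k^{-1})^{-1/2}\,e^{-\sigma^\#/2}\,(e^{\partial_{\Theta^{-1}}}p)(\varphi_*).
\]
Here the determinants are Fredholm determinants, $\varphi_*$ is the critical point, and $\sigma^\#$ is the critical value. At $\varphi_*$ the normal derivatives match, so $u$ is the solution on $X^\#$ and $\sigma^\#$ is the form associated with $X^\#$.

The fields on $X^\#$ vanishing on $\partial X^\#$ decompose, orthogonally for the energy, into those vanishing on the slice and the image of $\Pi$. Hence
\begin{equation}\label{e:Krein}
G^\#=G+\Pi\Theta^{-1}\Pi^*.
\end{equation}
The last term is smooth on the interior of $X$. By Lemma~\ref{l:T}(1,2), $e^{\partial_{\Theta^{-1}}}$ thus turns $T_G(A)$ into $T_{G^\#}(A)$. It remains to check that
\[
\frac{\det P_{X^\#}}{\det P_X}\cdot\frac{\det P_{C_k^-}\det P_{C_k^+}}{\det P_{C_k}}=\det(\Theta\Theta_k^{-1}).
\]
This is the relative form of the formula of \cite{BFK92}, and their argument applies. Add $\zeta\ge0$ to $P$. By \eqref{e:Krein}, its analogue for $C_k$, and $\partial_\zeta\Theta=\Pi^*\Pi$, the logarithms of the two sides have the same $\zeta$-derivatives of high order. So they differ by a polynomial. Both tend to zero as $\zeta\to\infty$. On the left, this is because the alternating sum of the heat traces vanishes to infinite order at time zero, by the locality of heat kernels ($F$ is supported away from $C_k$). On the right, $\Theta-\Theta_k\to0$ in trace norm, because the solutions decay rapidly away from the slice. Hence the polynomial vanishes.

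(2) Let $\widetilde G$ and $\widetilde\sigma$ refer to $F\oplus F'$. Coercivity gives $\widetilde\sigma\ge\varepsilon|a'|^2-C|a|^2$, so the integral converges in norm by the proof of Lemma~\ref{l:nuclear}. The part of $\widetilde\sigma$ quadratic in $a'$ is $(1+F'GF'^*)^{-1}$. The critical point is $a'=F'u$, with critical value $\sigma$. We conclude as in (1), using
\[
G=\widetilde G+\widetilde GF'^*(1+F'GF'^*)F'\widetilde G,\qquad\det(P_X+F'^*F')=\det P_X\,\det(1+F'GF'^*).
\]

(3) We have $Pu=F^*(a-Fu)$ and $K_G=F^*FG$. Therefore, at $\Phi=u$,
\[
D_G=\Big\langle a-Fu-FG\frac\delta{\delta\Phi},\;F\frac\delta{\delta\Phi^\dag}\Big\rangle .
\]
On the other hand, $\frac12\partial_a\sigma=a-Fu$ and $\partial_au=GF^*$. So the first entry acts on the amplitude as $-\partial_a$, and the second as $\partial_{a^\dag}$.
\end{proof}

\section{From Gaussian amplitudes to interacting states}\label{s:states}

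From now on we work over $R=\C[\lambda]/(\lambda^{n+1})$. In amplitudes the antifields are evaluated at $F^*a^\dag$, which vanishes near the germs under consideration. There we thus have $V(\rho)=O(\lambda)$.

\subsection{The telescoping identity}
Fix a smooth function $\varrho$ that is $0$ near $(-\infty,-1]$ and $1$ near $[-\frac12,\infty)$. The function $\rho_k(t)=\varrho(2^kt)$ switches the interaction on between the slices $t_k$ and $t_{k+1}$. The corresponding function for $\overline\Sigma$ is $\bar\rho_l(t)=\rho_l(-t)$. For $m>k$ define
\[
\Gamma_{km}=\prod_{k<j<m}\big(1-e^{V(\rho_k-\rho_j)}\big).
\]
This multilocal functional is supported in $t_k<t<t_m$ and is $O(\lambda^{m-k-1})$. Since $\Gamma_{km}e^{V(\rho_k-\rho_m)}=\Gamma_{km}-\Gamma_{k,m+1}$ and $\Gamma_{k,k+1}=1$, we get the finite sum
\begin{equation}\label{e:gap}
e^{-V(\rho_k\bar\rho_l)}=\sum_{m>k}\Gamma_{km}\;e^{-V(\rho_m\bar\rho_l)} .
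\end{equation}
In the $m$-th term, the two factors lie on opposite sides of the slice $t_m$. So Proposition~\ref{p:free}(1) applies to each term.

\subsection{The space of states}
Let $\Sigma$ be connected and set $\widetilde\cH_\Sigma=\bigoplus_{k\ge k_0}\sH_k\otimes R$. We think of $x\in\sH_k$ as a free state on the $k$-th slice, followed by the interaction $V(\rho_k)$. Using \eqref{e:freepairing}, we regard amplitudes as multilinear forms or as operators. For $x\in\sH_k(\Sigma)$ and $y\in\sH_l(\overline\Sigma)$ we define
\[
\langle x,y\rangle=\cA_{[t_k,-t_l]}\big[e^{-V(\rho_k\bar\rho_l)}\big](x\otimes y),\qquad Ux=\sum_{m>k}\cA_{[t_k,t_m]}[\Gamma_{km}]\,x,
\]
where the $m$-th term of $Ux$ lies in $\sH_m\otimes R$. By \eqref{e:gap} and Proposition~\ref{p:free}(1),
\begin{equation}\label{e:Uinv}
\langle Ux,y\rangle=\langle x,y\rangle=\langle x,Uy\rangle .
\end{equation}
If $\Sigma$ has components $\Sigma_1,\dots,\Sigma_b$, let $\widetilde\cH_\Sigma$ be the direct sum of the spaces $(\sH_{k_1}\hot\cdots\hot\sH_{k_b})\otimes R$, with projective tensor products. It carries the product pairing and commuting operators $U_1,\dots,U_b$.

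\begin{definition}
The \emph{space of states} is $\cH_\Sigma=\widetilde\cH_\Sigma\big/\sum_i(1-U_i)\widetilde\cH_\Sigma$. Its bounded sets are the images of the bounded subsets of finite sums of summands.
\end{definition}

Since $U$ raises the index, the quotient does not depend on $k_0$. So $\cH_\Sigma$ depends only on the germ.

\begin{proposition}\label{p:radical}
An element $x\in\widetilde\cH_\Sigma$ vanishes in $\cH_\Sigma$ if and only if $\langle x,y_1\otimes\cdots\otimes y_b\rangle=0$ for all $y_i\in\sH_{l_i}(\overline\Sigma_i)$ with $l_i$ large. Moreover, $\cH_\Sigma$ has the properties stated in Theorem~\ref{t:main}(i).
\end{proposition}

\begin{proof}
One implication is \eqref{e:Uinv}. For the other, first let $\lambda=0$. Then $U$ is the free propagation $\sH_k\to\sH_{k+1}$, so $\cH_\Sigma$ is the inductive limit. We may therefore assume that $x$ lies in a single summand.

Suppose that $b=1$ and $x\in\sH_k$. Let $A$ be a product of linear functionals $\int\langle j,\Phi\rangle$, with $j$ supported inside the slab $[-t_l,-t_{l-1}]$. Let $y\in\sH_l(\overline\Sigma)$ be its amplitude on this slab, with boundary value zero at $-t_{l-1}$. By Proposition~\ref{p:free}(1), the vanishing of all such $\langle x,y\rangle$ means that
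\[
\mathbb E_k\big[x\,e^{-\sigma(\varphi)/2}\,p(\varphi)\big]=0
\]
for every polynomial $p$ in the linear forms $\int\langle j,\Pi\varphi\rangle$. Here $\sigma$ and the Poisson operator $\Pi$ are those of $[t_k,-t_{l-1}]$, with boundary value zero at the far end.

These linear forms are dense in $L^2$ of the slice. Indeed, if they all vanish on $\varphi$, then $\Pi\varphi$ vanishes on an open subset of a connected slab. By unique continuation for Laplace-type operators, $\Pi\varphi=0$ and so $\varphi=0$. Hence the polynomials $p$ are dense in $\sH_k$, and $xe^{-\sigma/2}=0$. The even part of $e^{-\sigma/2}$ is a bounded positive function and the odd part is invertible, so $x=0$.

Thus the functionals $\langle\ ,y\rangle$ are dense in the dual of $\sH_k$. Hilbert spaces have the approximation property, so products of such functionals separate the points of a projective tensor product. This settles the case $\lambda=0$ for every $b$.

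Now suppose that $x=\lambda^jx'$ pairs to zero with all the $y_i$, where $j\le n$. Then $x'$ does so modulo $\lambda$, and therefore
\[
x'\in\sum_i(1-U_i)\widetilde\cH_\Sigma+\lambda\widetilde\cH_\Sigma .
\]
So $x$ is equivalent to a multiple of $\lambda^{j+1}$, and iterating proves the first claim. The case $j=n$ shows that $\ker\lambda^n=\operatorname{im}\lambda$ on $\cH_\Sigma$, which means that $\cH_\Sigma$ is free over $R$.

Finally, the subspace $\sum_i(1-U_i)\widetilde\cH_\Sigma$ is closed, being a common kernel of bounded functionals. So $\cH_\Sigma$ is complete. The completed bornological tensor product commutes with direct sums and cokernels, and on Banach spaces it is the projective one \cite{Mey07}. Hence $\cH_\Sigma=\cH_{\Sigma_1}\hot_R\cdots\hot_R\cH_{\Sigma_b}$.
\end{proof}

\subsection{The state of a bordism}
Let $M$ be an Einstein bordism with boundary components $\Sigma_1,\dots,\Sigma_b$. A residual map $F$ on $M$ is \emph{admissible} if
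\[
\int_M\big(|\nabla u|^2+\langle u,Yu\rangle\big)+|Fu|^2
\]
is positive definite on $H^1(M)$. By Rellich's theorem this form is then coercive. If $F$ is admissible, so is any $F\oplus F'$. It also remains admissible on a glued bordism $M^\#$, since $H^1(M^\#)\subset H^1(M)$.

Admissible maps exist. Take an orthonormal basis $(f_j)$ of $L^2$ consisting of smooth sections supported in the interior, and let $F_mu=(m\langle f_j,u\rangle)_{j\le m}$. If no $F_m$ were admissible, there would be $u_m$ with $\|u_m\|=1$ and $\|\nabla u_m\|^2+|F_mu_m|^2\le\max|Y|$. A subsequence would converge in $L^2$ to a unit vector orthogonal to all the $f_j$, which is impossible.

Fix an admissible $F$. Let $M_{\mathbf m}$ be $M$ truncated at the slices $t_{m_i}$, and let $M^{\mathbf l}$ be $M$ extended to the slices $-t_{l_i}$. For large indices both are pieces. Indeed, coercivity survives a small displacement of the boundary, the boundary term in $\cE$ is $O(t)$, and attaching slabs preserves coercivity.

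\begin{definition}
Let $A$ be a multilocal functional supported in the interior of $M$. For large $k$, let $\rho_k^{(i)}$ and $\Gamma^{(i)}_{km}$ refer to $\Sigma_i$, and set $\chi=1-\sum_i\rho_k^{(i)}$. The \emph{state} of $M$ with insertion $A$ is the class
\[
Z_M[A]=\sum_{m_1,\dots,m_b>k}\cA_{M_{\mathbf m}}\Big[A\,e^{-V(\chi)}\prod_i\Gamma^{(i)}_{km_i}\Big]\in\cH_{\partial M}.
\]
We write $Z_M=Z_M[1]$.
\end{definition}

At each order in $a^\dag$ this is a finite sum of amplitudes of multilocal functionals, so Lemma~\ref{l:nuclear} applies.

\begin{theorem}\label{t:gluing}
The state $Z_M[A]$ is independent of $k$ and multiplicative under disjoint unions. If $M^\#$ is obtained by gluing two boundary components $\Sigma$ and $\overline\Sigma$, then $Z_{M^\#}[A]=\tr_\Sigma Z_M[A]$.
\end{theorem}

\begin{proof}
Let $y=y_1\otimes\cdots\otimes y_b$ with $y_i\in\sH_{l_i}(\overline\Sigma_i)$. Pairing with $y$ attaches the slabs $[t_{m_i},-t_{l_i}]$ to $M_{\mathbf m}$, which produces $M^{\mathbf l}$. We apply Proposition~\ref{p:free}(1) to each term and then sum with \eqref{e:gap}. The result is
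\begin{equation}\label{e:key}
\langle Z_M[A],y\rangle=\cA_{M^{\mathbf l}}\big[A\,e^{-V(\bar\rho_{\mathbf l})}\big](y),
\end{equation}
where $\bar\rho_{\mathbf l}$ equals $1$ on $M$ and $\bar\rho_{l_i}$ on the $i$-th extension. By Proposition~\ref{p:radical}, this characterizes $Z_M[A]$. The right-hand side does not involve $k$ and is multiplicative.

For the gluing formula, pair $\tr_\Sigma Z_M[A]$ with vectors $y_i$ on the remaining components. In the term with indices $m$ at $\Sigma$ and $m'$ at $\overline\Sigma$, the pairing $\tr_\Sigma$ inserts the slab $[t_m,-t_{m'}]$. This gives an amplitude on $(M^\#)^{\mathbf l}$. Using \eqref{e:gap} on both sides of $\Sigma$, we have
\[
\sum_{m,m'>k}\Gamma_{km}\,\overline\Gamma_{km'}\,e^{-V(\rho_m\bar\rho_{m'})}=e^{-V(\rho_k\bar\rho_k)}.
\]
Since $\chi+\rho_k\bar\rho_k=1$ on the neck, we obtain the right-hand side of \eqref{e:key} for $M^\#$.
\end{proof}

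\section{Dealing with the gauge symmetry}\label{s:BFV}

So far we have not used the quantum master equation. We now use it to construct $\Omega$.

\subsection{The BRST current}
For a smooth function $\eta$ set $V_\eta(\Phi,\Phi^\dag)=V(\Phi,\eta\Phi^\dag)$, and define
\[
B(\eta)=\cQ(-V_\eta),\qquad J(\eta)=B(\eta)\big|_{\Phi^\dag=0}.
\]
Recall that $\cQ$ is local and lowers the number of antifields by one. On an open set where $\eta$ is constant, we thus have $B(\eta)=\eta\,\cQ(-V)(\Phi,\eta\Phi^\dag)$, which vanishes by Theorem~\ref{t:QME}. So $B(\eta)$ and $J(\eta)$ are local functionals supported in $\supp d\eta$. They have no constant terms, since their ghost number is one. Counting antifields also shows that $J(\eta)$ is linear in $\eta$.

If $\rho=1$ near $\supp\eta$, then $V(\rho)_\eta$ contains no antifields where it differs from $V_\eta$. Therefore
\begin{equation}\label{e:breaking}
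\cQ\big(-V(\rho)_\eta\big)=B(\eta).
\end{equation}

\begin{remark}
By Proposition~\ref{p:Ward}(3), the tree part of $-J(\eta)$ is the variation of the gauge-fixed action under the BRST transformation with parameter $\eta$. This is the Noether current integrated against $d\eta$. For a step function $\eta$ and on solutions, it is the BRST charge of a slice. In this sense, the operator below quantizes the boundary BFV action with its nonminimal sector.
\end{remark}

\subsection{The BFV operator}
Let $J_k=J(1-\rho_{k+1})$, which is supported in $t_{k+1}<t<t_{k+2}$. Let $\bar J_l=J(1-\bar\rho_{l+1})$ be its counterpart for $\overline\Sigma$. For $x\in\sH_k$ we define
\[
\Omega x=\sum_{m>k+1}\cA_{[t_k,t_m]}\big[J_k\,e^{-V(\rho_k-\rho_{k+1})}\,\Gamma_{k+1,m}\big]\,x .
\]
For disconnected $\Sigma$, we let $\Omega$ be the sum of the operators of the components.

\begin{theorem}\label{t:Omega}
The operator $\Omega$ descends to a bounded operator on $\cH_\Sigma$. It satisfies
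\[
\langle\Omega x,y\rangle+(-1)^{|x|}\langle x,\Omega y\rangle=0\qquad\text{and}\qquad\Omega^2=0 .
\]
\end{theorem}

\begin{proof}
We may assume that $\Sigma$ is connected. Let $x\in\sH_k(\Sigma)$ and $y\in\sH_l(\overline\Sigma)$, and write
\[
\langle\!\langle A\rangle\!\rangle=\cA_{[t_k,-t_l]}\big[A\,e^{-V(\rho_k\bar\rho_l)}\big](x\otimes y).
\]
By \eqref{e:gap} and Proposition~\ref{p:free}(1),
\begin{equation}\label{e:insert}
\langle\Omega x,y\rangle=\langle\!\langle J_k\rangle\!\rangle,\qquad(-1)^{|x|}\langle x,\Omega y\rangle=\langle\!\langle\bar J_l\rangle\!\rangle,\qquad\langle\Omega x,\Omega y\rangle=\pm\langle\!\langle J_k\bar J_l\rangle\!\rangle .
\end{equation}
Take $\eta=\rho_{k+1}\bar\rho_{l+1}$ and $W=-V(\rho_k\bar\rho_l)_\eta$. By \eqref{e:breaking}, $\cQ(W)=B+\bar B$, where $B$ is supported in $t<0$ and $\bar B$ in $t>0$. At $\Phi^\dag=0$ they reduce to $-J_k$ and $-\bar J_l$.

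The slab has no residual fields. Hence \eqref{e:Ward} and Proposition~\ref{p:free}(3) give $\langle\!\langle J_k+\bar J_l\rangle\!\rangle=0$, which is the invariance of the pairing. By Proposition~\ref{p:radical}, it implies that $\Omega$ descends to $\cH_\Sigma$. Boundedness follows from Lemma~\ref{l:nuclear}.

By Proposition~\ref{p:Ward}(2), $\cQ'_W(B)+\cQ'_W(\bar B)=0$. The two terms have disjoint supports and no constant part, so each of them vanishes. We differentiate \eqref{e:Ward} in the direction $B$, with an auxiliary odd parameter, and use $B^2=0$. This gives
\[
D_GT_G(Be^W)=\pm T_G(B\bar Be^W).
\]
Proposition~\ref{p:free}(3) now yields $\langle\!\langle J_k\bar J_l\rangle\!\rangle=0$. Hence $\langle\Omega^2x,y\rangle=\pm\langle\Omega x,\Omega y\rangle=0$ for all $y$, and so $\Omega^2x=0$ in $\cH_\Sigma$.
\end{proof}

\subsection{The modified quantum master equation}

\begin{theorem}\label{t:mQME}
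Let $M$ be an Einstein bordism with an admissible residual map. Let $W$ be a local functional of ghost number zero, supported in the interior of $M$, with coefficients in a nilpotent graded algebra. Then
\[
(\Omega+\Delta)\,Z_M[e^W]=-Z_M\big[\cQ(W-V)\,e^W\big].
\]
In particular, $(\Omega+\Delta)Z_M=0$.
\end{theorem}

\begin{proof}
Note that $\cQ(W-V)$ is supported in $\supp W$, by Theorem~\ref{t:QME}. We pair with $y$ as in \eqref{e:key}. On $M^{\mathbf l}$, let $\eta$ be equal to $1$ on $M$ and to $\bar\rho_{l_i+1}$ on the $i$-th extension. Then $J(\eta)=-\sum_i\bar J_{l_i}$. We move $\Omega$ onto $y$ by Theorem~\ref{t:Omega}, apply \eqref{e:key}, and sum as in \eqref{e:insert}. This gives
\[
\langle\Omega Z_M[e^W],y\rangle=\cA_{M^{\mathbf l}}\big[J(\eta)\,e^{W-V(\bar\rho_{\mathbf l})}\big](y).
\]
By locality and \eqref{e:breaking},
\[
\cQ\big(W-V(\bar\rho_{\mathbf l})_\eta\big)=\cQ(W-V)+B(\eta).
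\]
The antifield $F^*a^\dag$ is supported in the interior of $M$, where $\eta=1$. In an amplitude we may therefore replace $V(\bar\rho_{\mathbf l})_\eta$ by $V(\bar\rho_{\mathbf l})$, and $B(\eta)$ by $J(\eta)$. Then \eqref{e:Ward} and Proposition~\ref{p:free}(3) give
\[
\cA_{M^{\mathbf l}}\big[(\cQ(W-V)+J(\eta))\,e^{W-V(\bar\rho_{\mathbf l})}\big]=-\Delta\,\cA_{M^{\mathbf l}}\big[e^{W-V(\bar\rho_{\mathbf l})}\big].
\]
We conclude by \eqref{e:key} and Proposition~\ref{p:radical}.
\end{proof}

\begin{remark}
An infinitesimal change of gauge fixing in the interior changes $V$ by $\cQ'_{-V}(\Psi')$, with $\Psi'$ local of ghost number $-1$. The part of Theorem~\ref{t:mQME} linear in $W$ shows that the state then changes by the exact term $(\Omega+\Delta)Z_M[\Psi']$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The counterterms are those of Theorem~\ref{t:QME}. Part (i) and the nondegeneracy of the pairing are Proposition~\ref{p:radical}. The rest of (ii) is Theorem~\ref{t:Omega}, and (iv) is Theorem~\ref{t:gluing}.

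The mQME in (iii) is Theorem~\ref{t:mQME}. If $F$ and $F'$ are admissible, Proposition~\ref{p:free}(2) applies to each term of the state for $F\oplus F'$. It shows that the states for $F$ and for $F'$ are both BV pushforwards of it.

For closed $M$ we have $Z_M=\cA_M[e^{-V}]$. This is the renormalized expansion of
\[
\int\mathcal D\Phi\;e^{-S_0(\Phi)-V(\Phi,F^*a^\dag)-\frac12|F\Phi-a|^2},
\]
which is the meaning of (v). If $P$ is invertible, one can also integrate out $a$ at $a^\dag=0$, rotating the contour in the finitely many negative directions. The computation in Proposition~\ref{p:free}(2) then gives the usual partition function $(\Ber P)^{-1/2}\,T_{P^{-1}}(e^{-V})(0)$.

Every construction uses only the metric, the residual map and the universal function $\varrho$, and commutes with reduction modulo powers of $\lambda$. This proves the last assertion.
\end{proof}

\appendix
\section{Detailed proof of Proposition \ref{p:anomaly}}\label{a:anomaly}

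The canonical transformations of Section~\ref{s:classical} are natural, polynomial and of weight zero. We may therefore work with the action \eqref{e:BV}, whose BV differential we denote by $s$.

Let $\ft=\C^N$ be the translation algebra, identified with its dual, and let $\fp=\so_N\ltimes\ft$. Let $\sS=\Sym\ft$ be the algebra of differential operators with constant coefficients. In a representation of $O(N)$, the $SO(N)$-invariants split into an \emph{even} and an \emph{odd} part according to the action of reflections. An odd invariant tensor contains a Levi-Civita symbol, so it has rank at least $N$.

\subsection{The linearized theory}
In flat space, the linear part of $s$ maps the jets of $\bar c$ isomorphically to those of $\bar c^\dag$. On the jets of $c^\dag,h^\dag,h,c$ it gives a complex of free $\sS$-modules
\[
0\to\sS\otimes\ft\to\sS\otimes S^2\ft\to\sS\otimes S^2\ft\to\sS\otimes\ft\to0
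\]
in degrees $-2,\dots,1$. The symbol $v\mapsto p\odot v$ of the first map is injective for every complex $p\ne0$. For $p^2\ne0$, its image is the kernel of the linearized Einstein operator. By the exactness criterion of \cite{BE73}, the complex is exact in negative degrees. We thus have exact sequences
\begin{gather}
0\to\sS\otimes\ft\to\sS\otimes S^2\ft\to\sS\otimes S^2\ft\to\cM\to0,\label{e:KT}\\
0\to\cW\to\cM\to\sS\otimes\ft\to\fp^*\to0.\label{e:Weyl}
\end{gather}
Here $\cM$ consists of the on-shell jets of $h$, and $\fp^*$ is spanned by $c^a$ and $\partial_{[a}c_{b]}$. The module $\cW$ of gauge invariants is spanned by the derivatives of the linearized Weyl tensor. It is the sum over $m\ge2$ of the spaces of traceless tensors of Young shape $(m,2)$.

\begin{lemma}\label{l:B}
Let $N\ge4$ and $\sB^p=H^p(\ft;\Sym\cW)^{SO(N)}$. Then $\sB^1=\sB^2=0$, and $\sB^p$ is even for $p\le N-2$.
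\end{lemma}

\begin{proof}
Let $\mathcal N$ be any $\ft$-module. The module $\sS\otimes\mathcal N$ is free, so its cohomology is $\mathcal N$, placed in degree $N$. Tensoring \eqref{e:KT} with $\mathcal N$, we see that $H^j(\ft;\cM\otimes\mathcal N)=0$ for $j<N-2$. In particular, $\cM\otimes\mathcal N$ has no invariants.

We also see that $H^{N-2}(\ft;\cM\otimes\mathcal N)$ is the space of $\mathcal N$-valued solutions of $\partial_av_b+\partial_bv_a=0$. Such solutions satisfy $\partial_a\partial_bv_c=0$, so they vanish if $\mathcal N$ has no invariants. Hence
\begin{equation}\label{e:depth}
H^j(\ft;\cM^{\otimes k})=0\qquad\text{for }k\ge2,\ j\le N-2 .
\end{equation}

We now treat the summands $\Sym^k\cW$ separately. For $k=0$, the invariants of $\wedge\ft$ lie in degrees $0$ and $N$, and the one in degree $0$ is even. For $k=1$, there are no invariants in $\wedge^p\ft\otimes\cW$. Indeed, the highest weights of $\cW$ have first entry at least $2$, and no such weight occurs in an exterior power.

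Let $k\ge2$ and $p\le N-2$. The $k$-th symmetric power of \eqref{e:Weyl} resolves $\Sym^k\cW$ by the modules
\[
\Sym^\alpha\cM\otimes\wedge^\beta(\sS\otimes\ft)\otimes\Sym^\gamma\fp^*,\qquad\alpha+\beta+\gamma=k .
\]
The $j$-th cohomology of such a module contributes to degree $p=j+\beta+2\gamma$. If $\beta\ge1$, then $j=N$, which is too large. If $\beta=0$ and $\alpha\ge1$, then $j\ge N-2$. This forces $\gamma=0$ and $\alpha=k$, and the contribution vanishes by \eqref{e:depth}.

What remains is a subquotient of $\wedge^j\ft\otimes\Sym^k\fp^*$, with $p=j+2k\ge4$. It consists of tensors of rank at most $p<N$, so its invariants are even. Since $2\le N-2$, both claims follow.
\end{proof}

\subsection{The full theory}
We use two standard facts. The first is the formal integrability of the Einstein equations \cite{Gas82}. On Einstein metrics, the algebra of polynomials in the curvature and its covariant derivatives at a point is freely generated by $\Lambda$ and a copy $\cW_0$ of $\cW$, and every finite jet is realized by a local solution. The second is the covariant algebraic Poincar\'e lemma \cite{Wal90}. A natural form of positive degree in the fields is $d$ of a natural form if it is closed and of form degree less than $N$, or if it has top degree and vanishing Euler--Lagrange derivatives. The primitive is obtained by covariant integration by parts, so it is polynomial if the form is.

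Let $\mathcal Z$ be the span of the coframe one-forms $\theta^a$ of $g$, of $\Lambda$ and $\cW_0$, and of the symmetrized covariant derivatives of $\Phi,\Phi^\dag$. Polynomial natural forms twisted by the orientation are the odd invariants in $\Sym\mathcal Z$. On them we have the differential
\[
\widetilde s=s+\theta^a\nabla_a .
\]
It raises both the weight and the total degree (form degree plus ghost number) by one. In each weight we complete with respect to the polynomial degree in $\mathcal Z$. This amounts to taking formal series in the fields.

By the Poincar\'e lemma, $O$ is the top component of an $\widetilde s$-cocycle of total degree $N+1$. If this cocycle is exact, the top component of a primitive, with its field-independent term removed, is the required $L$. So we must show that the cohomology vanishes in degree $N+1$.

Write $\widetilde s=\widetilde s_1+\widetilde s_2+\cdots$, where $\widetilde s_j$ raises the polynomial degree by $j-1$. The filtration is complete. It therefore suffices to show that the cohomology of $\widetilde s_2$ on $H(\widetilde s_1)$ vanishes in degree $N+1$, since a primitive can then be constructed order by order.

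The differential $\widetilde s_1$ is the flat linear one. Hence $H(\widetilde s_1)$ is the space of odd invariants of
\[
\wedge\ft^*\otimes\C[\Lambda]\otimes\Sym\cW_0\otimes\wedge\fp^*\otimes\Sym\cW .
\]
We change generators, replacing $c^a$ by $\widehat c^{\,a}=c^a+\theta^a$ and $w\in\cW$ by $\widehat w=w+w_0$, where $w_0\in\cW_0$ corresponds to $w$.

The $\widehat w$ are the linear parts of the covariant derivatives $\mathcal T$ of the Weyl tensor of $\widehat g$. These are tensors, so
\[
\widetilde s\,\mathcal T=\widehat c^{\,a}\nabla_a\mathcal T+(\nabla c)\cdot\mathcal T .
\]
We also have $\widetilde s\,\widehat c^{\,a}=\widehat c^{\,b}\nabla_bc^a$. Take the quadratic parts of these identities and of the covariant derivative of the second one. The symmetric part of $\nabla c$ and the higher derivatives of $c$ are $\widetilde s_1$-exact. We find that $\widetilde s_2$ acts on $(\widehat c^{\,a},\nabla_{[a}c_{b]},\widehat w)$ as the Chevalley--Eilenberg differential of $\fp$ with coefficients in $\Sym\cW$. On $(\theta^a,w_0)$ it acts as that of $\ft$ with coefficients in $\Sym\cW_0$, and it kills $\Lambda$.

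By the Hochschild--Serre theorem \cite{HS53}, $H(\fp;\Sym\cW)=H(\so_N)\otimes\sB$. The cohomology of $\widetilde s_2$ is therefore the odd part of
\[
\sB\otimes\sB\otimes H(\so_N)\otimes\C[\Lambda].
\]
Recall that $H(\so_N)$ is an exterior algebra on generators of degree at least $3$. They are all even under reflections, except for one generator of degree $N-1$ when $N$ is even.

Consider an odd product of total degree $N+1$ in the first three factors. One of its factors is odd, and by Lemma~\ref{l:B} it has degree at least $N-1$. Its degree is not $N+1$, because $\sB^{N+1}=0$ and because the odd classes of $\so_N$ have degree $N-1$ or at least $N+2$. So the other two factors have total degree $1$ or $2$. But $\sB$ and $H(\so_N)$ both vanish in degrees $1$ and $2$. Hence there is no cohomology in degree $N+1$, and the proposition follows. \qed

\end{document}
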